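\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\def\qed{\hfill$\square$\medskip}
\def\pf{\noindent{\it Proof.} }
\def\P{\mathbf{P}}\def\E{\mathbf{E}}\def\Z{\mathbb{Z}}
\def\La{\Lambda}\def\eps{\varepsilon}\def\lra{\leftrightarrow}

\begin{document}

\noindent{\LARGE\bf Bounded Passage Times in Critical}

\medskip
\noindent{\LARGE\bf First-Passage Percolation in All Dimensions}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Consider first-passage percolation on $\Z^d$, $d\ge2$,
with weights that vanish with the critical probability and whose
distribution function grows at least linearly at the origin. The passage
time to infinity is shown to be finite, and the passage time between any
two sites is shown to be at most the sum of their passage times to
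infinity. Consequently, point-to-point passage times converge in law
without centering or scaling.

\section{Introduction}

Let $d\ge2$ and let $p_c\in(0,1)$ be the critical probability of bond
percolation on the nearest-neighbour lattice $\Z^d$. Write $|x|$ for the
maximum norm, $\La_n=\{x:|x|\le n\}$ and $\partial\La_n=\{x:|x|=n\}$.
Attach to the edges independent weights $w(e)\in[0,\infty)$ with common
distribution function $F$. The {\it time} of a path is the sum of the
weights of its edges. For $S\subset\Z^d$ let $T_S(x,y)$ be the infimum of
the times of the paths from $x$ to $y$ with all vertices in $S$, where
$\inf\emptyset=\infty$. We write $T=T_{\Z^d}$ and take a further infimum
when $x$ or $y$ is replaced by a set. The {\it passage time to infinity}
is the increasing limit
\begin{equation}\label{1.1}
\rho(x)=\lim_{n\to\infty}\rho_n(x),\qquad
\rho_n(x)=T(x,x+\partial\La_n).
\end{equation}
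The behaviour of $T$ depends first of all on $F(0)$. If $F(0)<p_c$, then
$T(0,x)$ grows linearly in $|x|$; see Kesten \cite{K86a}. If $F(0)>p_c$,
the edges of weight zero form an infinite cluster and $T(0,x)$ converges
in law; see Zhang \cite{Z95}. The remaining case $F(0)=p_c$ is called
{\it critical}.

Whether critical passage times stay bounded depends on the small positive
weights. In the plane this question has a complete answer. We answer it
in every dimension under the condition
\begin{equation}\label{1.2}
F(0)=p_c\qquad\mbox{and}\qquad
\liminf_{t\downarrow0}\frac{F(t)-p_c}{t}>0 .
\end{equation}
No moment assumption is made. The condition holds whenever the positive
weights have a density bounded below near zero, as uniform weights do.
The basic example is
\begin{equation}\label{1.3}
F_0(t)=1-(1-p_c)e^{-t},\qquad t\ge0,
\end{equation}
to which we refer as the case of {\it exponential weights}. We shall prove
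that under (\ref{1.2}), almost surely,
\begin{equation}\label{1.4}
T(x,y)\le\rho(x)+\rho(y)<\infty\qquad\mbox{for all } x,y\in\Z^d .
\end{equation}
Thus every site reaches infinity in finite time, and no further time is
needed to pass from one route to infinity to another. Theorems~\ref{t2.1},
\ref{t4.1} and \ref{t4.2} give the following description:
\begin{itemize}
\item[(i)] as $|x|\to\infty$, the time $T(0,x)$ converges in law to the
sum of two independent copies of $\rho(0)$;
\item[(ii)] the ball $\{x:T(0,x)\le t\}$ is finite for $t<\rho(0)$;
\item[(iii)] for $t>\rho(0)$ this ball has the strictly positive density
$G(t-\rho(0))$ in $\Z^d$, where $G$ is the distribution function of
$\rho(0)$;
\item[(iv)] for exponential weights, $\E\,T(x,y)\le2p_c$ for all $x$ and
$y$, in every dimension.
\end{itemize}

The critical case has been studied mainly for $d=2$; see Auffinger {\it et
al} \cite[Section~3.7]{ADH17} for a survey. For weights taking the values
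$0$ and $1$, Chayes {\it et al} \cite{CCD86} found logarithmic growth, and
Kesten and Zhang \cite{KZ97} proved a central limit theorem. Zhang
\cite{Z99} discovered that $\rho(0)$ is finite for some critical laws and
infinite for others. The work closest to ours is that of Damron {\it et
al} \cite{DLW17}, who proved that for $d=2$ one has $\rho(0)<\infty$ a.s.\
if and only if
\begin{equation}\label{1.5}
\sum_{k\ge2}F^{-1}(p_c+2^{-k})<\infty .
\end{equation}
These results rest on planar crossing estimates. In the plane the first
inequality in (\ref{1.4}) is automatic, since any two sites are surrounded
by a circuit of weight zero. For $d\ge3$, Chayes \cite{C91} showed that
with weights $0$ and $1$ the mean passage time grows more slowly than any
power of the distance. To our knowledge, for general $d$ neither
inequality in (\ref{1.4}) was known even for the law (\ref{1.3}). Two
routes to infinity need not cross when $d\ge3$, and our proof has to join
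them without circuits. It does not use the lace expansion, nor any
information on whether percolation occurs at $p_c$.

In Section~2 we construct an auxiliary random path. We show that a growing
ball absorbs a site at a rate bounded below by the chance that this path,
started from the site, hits the ball. This is a localized form of the
criterion $\varphi_{p_c}(S)\ge1$ of Duminil-Copin and Tassion \cite{DT16},
and we follow them in exploring towards the site from the outside. The
path is obtained by a limit like the one defining Kesten's incipient
infinite cluster \cite{K86b}. Section~3 contains the main step: balls of
arbitrarily small radius have positive mean upper density. There we grow
balls from randomly placed sources, which play the part of the ghost field
of Aizenman and Barsky \cite{AB87}. We thin the sources repeatedly and use
the result of Section~2 to recover the lost density in a short time. The
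combination of reflections with the Harris inequality in Lemma~\ref{l3.1}
is a known device; see e.g.\ Cerf \cite{C15}. In Section~4 we deduce
(\ref{1.4}) for general weights. That section adapts the merging argument
of Newman and Schulman \cite{NS81} and the sprinkling argument of Grimmett
and Marstrand \cite{GM90}.

\section{Growth with exponential weights}

Let $\P_p$ be the law of Bernoulli bond percolation with parameter $p$ and
let $\theta(p)=\P_p\{0\lra\infty\}$. We write $x\lra_S y$ if an open path
with all vertices in $S$ joins $x$ to $y$. Two classical inequalities will
be used. The inequality of van den Berg and Kesten \cite{BK85} concerns
increasing events that depend on finitely many edges. It says that the
$\P_p$-probability that they occur on disjoint sets of open edges is at
most the product of their probabilities. The inequality of Harris
\cite{H60} says that decreasing events of independent real random
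variables are positively correlated.

\begin{lemma}\label{l2.1} There is a random infinite self-avoiding path
$\Gamma$ from the origin with the following property. For every finite set
$S\ni0$ and all neighbours $y\in S$ and $z\notin S$,
\begin{equation}\label{2.1}
\P\{\Gamma\mbox{ first leaves $S$ by the step from $y$ to $z$}\}
\le p_c\,\P_{p_c}\{0\lra_S y\}.
\end{equation}
\end{lemma}

\pf Let $p>p_c$, so that $\theta(p)>0$. Under
$\P_p\{\,\cdot\,|\,0\lra\infty\}$ let $\Gamma^p$ be the lexicographically
first infinite self-avoiding open path from the origin. Suppose that it
first leaves $S$ by the step from $y$ to $z$. Then for every $n$ the three
events $\{0\lra_S y\}$, $\{yz\mbox{ is open}\}$ and $\{z\lra
z+\partial\La_n\}$ occur on disjoint sets of edges. Applying the van den
Berg--Kesten inequality and letting $n\to\infty$, we bound the conditional
probability of this exit by
\[
\theta(p)^{-1}\,\P_p\{0\lra_S y\}\,p\,\theta(p)=p\,\P_p\{0\lra_S y\}.
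\]
The infinite self-avoiding paths from the origin form a compact metrizable
space in the product topology. Hence $\Gamma^p$ converges in law to some
$\Gamma$ along a sequence $p\downarrow p_c$. The event in (\ref{2.1})
depends only on the first $|S|$ steps, and $\P_p\{0\lra_S y\}$ is a
polynomial in $p$. The bound therefore passes to the limit. \qed

From now until the end of Section~3 the weights have the law (\ref{1.3}).
Let $\La\subset\Z^d$ be finite and let $\Xi$ be a random subset of $\La$,
independent of the weights. We call its points {\it sources} and set
\begin{equation}\label{2.2}
A_t=\{x\in\La:T_\La(x,\Xi)\le t\},\qquad t\ge0 .
\end{equation}
By an {\it $n$-arm from $x$} we mean a deterministic self-avoiding path
that starts at $x$, stays in $x+\La_n$ and ends on $x+\partial\La_n$.

\begin{lemma}\label{l2.2} Suppose that $x+\La_n\subset\La$, and let
$t\ge0$ and $\beta\in[0,1]$. If $\P\{\gamma\cap A_t\ne\emptyset\}\ge\beta$
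for every $n$-arm $\gamma$ from $x$, then
\[
\P\{x\in A_{t+s}\}\ge\beta(1-e^{-s/p_c}),\qquad s\ge0 .
\]
\end{lemma}

\pf Fix $r\ge0$ and $A\subset\La$. We have $A_r=A$ if and only if
$\Xi\subset A$, $T_A(z,\Xi)\le r$ for all $z\in A$, and
\begin{equation}\label{2.3}
w(zy)>r-T_A(z,\Xi)\quad\mbox{for all neighbours $z\in A$ and
$y\in\La\setminus A$}.
\end{equation}
On this event, $\Xi$ and the weights inside $A$ determine $\{A_v:v\le
r\}$. Condition on the event and on these variables. The thresholds in
(\ref{2.3}) are non-negative, so the excesses over them are independent
exponential variables of mean one. The weights inside $\La\setminus A$ are
independent of the excesses and keep their original law.

It follows that $\{A_r:r\ge0\}$ is a finite Markov chain. From the state
$A$, each edge $zy$ in (\ref{2.3}) rings at rate one, and the cluster of
$y$ in an independent critical percolation on $\La\setminus A$ is then
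added to $A$. Hence $u(r)=\P\{x\in A_r\}$ satisfies
\[
u'(r)=\sum_{A\not\ni x}\P\{A_r=A\}
\sum_{zy}\P_{p_c}\{x\lra_{\La\setminus A}y\},
\]
where the inner sum runs over the edges in (\ref{2.3}).

Take $\Gamma$ from Lemma~\ref{l2.1}, independent of the weights and of
$\Xi$. Let $\Gamma_x$ be the path $x+\Gamma$ stopped at its first visit to
$x+\partial\La_n$. It is contained in $\La$. If $x\notin A$ and $\Gamma_x$
meets $A$, then $x+\Gamma$ first leaves $\La\setminus A$ through one of
the edges in (\ref{2.3}). By (\ref{2.1}) and translation invariance, the
inner sum is thus at least $p_c^{-1}\P\{\Gamma_x\cap A\ne\emptyset\}$.
Since $A_r\supset A_t$ for $r\ge t$, we obtain
\[
u'(r)\ge p_c^{-1}\P\{x\notin A_r,\ \Gamma_x\cap A_r\ne\emptyset\}
\ge p_c^{-1}(\beta-u(r)),\qquad r\ge t .
\]
Integration gives the assertion. \qed

\begin{theorem}\label{t2.1} For exponential weights,
$\P\{\rho(0)>s\}\le e^{-s/p_c}$ for all $s\ge0$. In particular,
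$\E\,\rho(0)\le p_c$.
\end{theorem}

\pf Apply Lemma~\ref{l2.2} with $\La=\La_n$, $\Xi=\partial\La_n$, $x=0$,
$t=0$ and $\beta=1$. This gives $\P\{\rho_n(0)>s\}\le e^{-s/p_c}$. Now let
$n\to\infty$. \qed

\section{Balls of positive density}

By Theorem~\ref{t2.1}, a ball of any positive radius is infinite with
positive probability. We now show that it also fills a positive fraction
of arbitrarily large boxes on average. For $t\ge0$, $r\ge1$, $x\in\Z^d$
and $j\in\Z$ let
\[
g(t,r,x)=\P\{T_{\La_r}(0,x)\le t\},\qquad
\chi(t,r)=\sum_x g(t,r,x),\qquad
\alpha(t,r,j)=\max_{x:\,x_1=j}g(t,r,x).
\]
These functions are non-decreasing in $t$ and $r$. By the symmetries of
the lattice, $\alpha$ is even in $j$ and $g(t,r,x)\le\alpha(t,r,x_i)$ for
each coordinate $i$. Concatenation of paths and the Harris inequality give
\begin{equation}\label{3.1}
g(s+t,q+r,x+y)\ge g(s,q,x)\,g(t,r,y).
\end{equation}

\begin{lemma}\label{l3.1} For $t\ge0$ and integers $n,r\ge1$ we have
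\[
\chi(2dt,2dr)\ge
\bigg[\frac1{2n}\Big(\sum_{|j|<n}\alpha(t,r,j)\Big)^2\bigg]^d .
\]
\end{lemma}

\pf Let $e_1,\dots,e_d$ be the unit vectors. Choose $x$ attaining the
maximum in $\alpha(t,r,j)$ and let $x'=(x_1,-x_2,\dots,-x_d)$. Then
$x+x'=2je_1$, so (\ref{3.1}) and symmetry give
$g(2t,2r,2je_i)\ge\alpha(t,r,j)^2$ for each $i$. By (\ref{3.1}) again,
\[
g\big(2dt,2dr,2(j_1,\dots,j_d)\big)\ge\prod_{i=1}^d\alpha(t,r,j_i)^2 .
\]
Sum over $|j_1|,\dots,|j_d|<n$ and use the Cauchy--Schwarz inequality.
\qed

We say that the sources have {\it intensity} $h$ if the sites of $\La$
belong to $\Xi$ independently with probability $h$. In that case
\begin{equation}\label{3.2}
\P\{y\in A_t\}=\E\big[1-(1-h)^{|D_y|}\big],\qquad
D_y=\{z\in\La:T_\La(y,z)\le t\}.
\end{equation}
This is a concave function of $h\in[0,1]$ that vanishes at zero. Hence
dividing the intensity by $k\ge1$ divides the probability by at most $k$.

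\begin{lemma}\label{l3.2} Let $\La=\La_R$ and let the sources have
intensity $h$. For all $y,y'\in\La$ and $t\ge0$,
\[
\P\{y\in A_t,\ y'\in A_t\}\le
\P\{y\in A_t\}\,\P\{y'\in A_t\}+g(2t,2R,y'-y).
\]
\end{lemma}

\pf Since $\La\subset y+\La_{2R}$, the last term bounds the probability
that $T_\La(y,y')\le2t$. If $T_\La(y,y')>2t$, a path in $\La$ from $y'$ of
time at most $t$ avoids $D_y$. The remaining part of the probability is
therefore at most
\[
\sum_{S\subset\La}\P\{D_y=S,\ S\cap\Xi\ne\emptyset,\
T_{\La\setminus S}(y',\Xi\setminus S)\le t\}.
\]
The first two conditions involve only the sources in $S$ and the edges
with an endpoint in $S$. The third involves only the other sources and
edges, and it implies $y'\in A_t$. By independence, the sum is at most
$\P\{y\in A_t\}\P\{y'\in A_t\}$. \qed

The next lemma replaces a lower bound on the density by its square root,
at the price of a larger box and a larger radius. Set
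\[
b=18d^2+d+4,\qquad k_*=(8db)^d .
\]

\begin{lemma}\label{l3.3} Let $k\ge k_*$ and $\ell\ge1$ be integers and
let $t\ge0$. If $\chi(t,\ell)\ge k^{-18d}\ell^d$, then
\[
\chi\big(4d(t+4b/k),L\big)\ge k^{-9d}L^d,\qquad\mbox{where }
L=4db\,k^{18d+1}\ell .
\]
\end{lemma}

\pf Let $n=k^{18d+1}\ell$ and $t^*=t+4b/k$, so that $L=4dbn$. It suffices
to prove that
\begin{equation}\label{3.3}
\sum_{|j|<n}\alpha(2t^*,2bn,j)>nk^{-4}.
\end{equation}
Indeed, Lemma~\ref{l3.1} then yields
\[
\chi(4dt^*,L)\ge\Big(\frac{n}{2k^8}\Big)^d
=(8db)^{-d}k^{-8d}L^d\ge k^{-9d}L^d .
\]
Suppose that (\ref{3.3}) is false. Take $\La=\La_{bn}$. For $0\le i\le
b-2$ let $\{A^i_s:s\ge0\}$ be the process (\ref{2.2}) with sources of
intensity $h_i=(3\ell)^{-d}k^{-i}$, and let $t_i=t+4(i+1)/k\le t^*$. We
shall prove by induction that
\begin{equation}\label{3.4}
\P\{x\in A^i_{t_i}\}\ge1/k\qquad\mbox{for all }x\in\La_{(b-2-i)n}.
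\end{equation}

Two observations are used at each stage. First,
$\frac12(1-e^{-4/(kp_c)})\ge1/k$. By Lemma~\ref{l2.2}, the inequality in
(\ref{3.4}) thus holds at $x$ as soon as every $n$-arm from $x$ meets
$A^i_{t_i-4/k}$ with probability at least $1/2$. Second, along an $n$-arm
from $x$ some coordinate changes by $n$. The arm therefore contains sites
$y_1,\dots,y_n$ such that this coordinate of $y_j-x$ equals $\sigma j$,
for a fixed sign $\sigma$.

{\it Step~1)} Let $i=0$ and consider an $n$-arm from $x\in\La_{(b-2)n}$.
The boxes $y_j+\La_\ell$ lie in $\La$. Let $E_j$ be the event that a path
in $y_j+\La_\ell$ of time at most $t$ joins $y_j$ to a source. We have
$h_0|\La_\ell|\le1$, and $1-(1-h_0)^N\ge h_0N/2$ whenever $h_0N\le1$. As
in (\ref{3.2}), this gives
\[
\P(E_j)\ge\tfrac12h_0\chi(t,\ell)\ge\tfrac12\,3^{-d}k^{-18d}.
\]
The boxes with $j=1,\,1+3\ell,\,1+6\ell,\dots$ are disjoint, so the
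corresponding events are independent. There are at least $k^{18d+1}/3$ of
them. Hence the arm misses $A^0_t$ with probability at most
$\exp\{-3^{-d}k/6\}\le1/2$. This proves (\ref{3.4}) for $i=0$.

{\it Step~2)} Let $1\le i\le b-2$ and assume (\ref{3.4}) for $i-1$. An
$n$-arm from $x\in\La_{(b-2-i)n}$ lies in $\La_{(b-1-i)n}$. Let $Z$ be the
number of sites among $y_1,\dots,y_n$ that belong to $A^i_{t_{i-1}}$. The
induction hypothesis and the remark after (\ref{3.2}) give $\E Z\ge
nk^{-2}$. By Lemma~\ref{l3.2} and the failure of (\ref{3.3}),
\[
\E Z^2\le(\E Z)^2+\sum_{j,j'=1}^n\alpha(2t^*,2bn,j-j')
\le(\E Z)^2+n^2k^{-4}\le2(\E Z)^2 .
\]
Thus $\P\{Z>0\}\ge(\E Z)^2/\E Z^2\ge1/2$, which proves (\ref{3.4}) for
$i$.

{\it Step~3)} Take $i=b-2$ and $x=0$ in (\ref{3.4}). The set $A^{b-2}_s$
is empty when there are no sources, so
\[
k^{-1}\le h_{b-2}|\La|\le(3\ell)^{-d}k^{2-b}(3bn)^d=b^dk^{-2}.
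\]
This contradicts $k\ge k_*>b^d$. Hence (\ref{3.3}) holds. \qed

\begin{theorem}\label{t3.1} For exponential weights and every $t>0$,
\begin{equation}\label{3.5}
\limsup_{n\to\infty}\frac1{|\La_n|}\sum_{x\in\La_n}\P\{T(0,x)\le t\}>0 .
\end{equation}
\end{theorem}

\pf Let $k_j=2^{2^j}$, so that $k_j^{-9d}=k_{j-1}^{-18d}$. Fix $I\ge1$ so
large that
\[
k_I\ge k_*\qquad\mbox{and}\qquad 4b\sum_{j\ge I}(4d)^j/k_j\le t .
\]
Let $J\ge I$. Starting from the trivial bound $\chi(0,1)\ge1\ge
k_J^{-18d}$, apply Lemma~\ref{l3.3} successively with
$k=k_J,k_{J-1},\dots,k_I$. The conclusion of each application is the
hypothesis of the next. We arrive at $\chi(s_J,L_J)\ge k_I^{-9d}L_J^d$,
where
\[
s_J=4b\sum_{j=I}^J(4d)^{j-I+1}/k_j\le t,\qquad
L_J=\prod_{j=I}^J4db\,k_j^{18d+1}.
\]
Now $L_J\to\infty$ as $J\to\infty$, while $I$ stays fixed. Since $T\le
T_{\La_n}$, the upper limit in (\ref{3.5}) is at least $2^{-d}k_I^{-9d}$.
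\qed

\section{Passage times with general weights}

Let now $F$ be any distribution function satisfying (\ref{1.2}). We first
transfer the two preceding theorems to $F$. After that, the argument uses
only local modifications and the fact that a product measure is mixing
under translations.

\begin{lemma}\label{l4.1} For every $t>0$ we have $\P\{\rho(0)\le t\}>0$,
and (\ref{3.5}) holds. Moreover, a.s.\ $\rho(x)<\infty$ for all $x$.
\end{lemma}

\pf Choose $c,t_0>0$ with $F(s)\ge p_c+cs$ for $0\le s\le t_0$. Let
$w(e)=F^{-1}(U_e)$ and $w_0(e)=F_0^{-1}(U_e)$, where the $U_e$ are
independent and uniform on $(0,1)$. If $w_0(e)\le ct_0$, then
\[
U_e\le F_0(w_0(e))\le p_c+w_0(e)\le F(w_0(e)/c),
\]
so $w(e)\le w_0(e)/c$. For $t\le t_0$, a path of $w_0$-time at most $ct$
therefore has $w$-time at most $t$. The first two assertions now follow
from Theorems~\ref{t2.1} and \ref{t3.1}. Since $\rho(x)\le
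T(x,y)+\rho(y)$, finiteness of $\rho$ at one site implies finiteness at
all sites. This event is translation invariant and has positive
probability, so it has probability one. \qed

Fix $t>0$ with $F(t)<1$; every sufficiently small $t$ has this property.
For finite $S\subset\Z^d$ let $B(S)=\{y:T(y,S)\le t\}$, and write
$B(x)=B(\{x\})$. We need a notion of density that is additive on these
sets.

By (\ref{3.5}) there are $\delta>0$ and $n_i\to\infty$ such that the
uniform measures $\mu_i$ on $\La_{n_i}$ satisfy $\E\,\mu_i(B(0))\ge\delta$.
List the finite subsets of $\Z^d$ as $S^1,S^2,\dots$. The vectors
$(2^{-a}\mu_i(B(S^a)))_{a\ge1}$ are bounded in the Hilbert space
$L^2(\P;\ell^2)$. By weak compactness and Mazur's lemma, suitable convex
combinations of them converge in norm, and hence a.s.\ along a
subsequence. We thus obtain deterministic finite convex combinations
$\nu_i$ of $\{\mu_j:j\ge i\}$ such that
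\begin{equation}\label{4.1}
\lim_{i\to\infty}\nu_i(B(S))\quad\mbox{exists a.s.\ for every finite }S.
\end{equation}
For $D\subset\Z^d$ put $m(D)=\limsup_i\nu_i(D)$. The set function $m$ is
deterministic, monotone and finitely subadditive. Since $n_i\to\infty$, it
is translation invariant and vanishes on finite sets. Define
\[
H=\{x\in\Z^d:m(B(x))>0\}.
\]
Translating the weights translates $H$. By (\ref{4.1}) and bounded
convergence we have $\E\,m(B(0))\ge\delta$, so $\P\{0\in H\}>0$.

\begin{lemma}\label{l4.2} Almost surely, $T(x,y)\le4t$ for all $x,y\in H$.
\end{lemma}

\pf Let $M=\sup_x m(B(x))$ and $M'=\sup_S m(B(S))$, where $S$ runs over
the finite sets. Both are translation invariant and hence a.s.\ constant,
and $M\le M'$. Given $\eps>0$, choose $n$ such that
$m(B(\La_n))>M'-\eps$ with positive probability. The set $B(\La_n)$ does
not depend on the weights inside $\La_n$, because a path to $\La_n$ can be
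stopped when it first enters $\La_n$. With positive probability, therefore,
this inequality holds and all the weights inside $\La_n$ vanish. On that
event $B(0)=B(\La_n)$. It follows that $M=M'$.

Now let $x,y\in H$ and choose $z$ with
\[
m(B(z))>M-\min\{m(B(x)),m(B(y))\}.
\]
If $B(z)$ and $B(x)$ were disjoint, (\ref{4.1}) would give
$m(B(\{x,z\}))=m(B(x))+m(B(z))>M'$, which is impossible. Thus
$T(x,z)\le2t$, and likewise $T(y,z)\le2t$. \qed

Since $F(t)>F(0)$ and $F$ is right continuous, we can fix $\eps\in(0,t)$
such that $q:=F(t)-F(\eps)>0$.

\begin{lemma}\label{l4.3} Almost surely, $T(x,H)\le2t$ for every site $x$
with $\rho(x)<\eps$.
\end{lemma}

\pf It suffices to treat $x=0$. For a finite set $S$ and $y\notin S$ let
$B^S(y)=\{v:T_{\Z^d\setminus S}(y,v)\le t\}$. Let $U(S)$ be the set of
edges $zy$ with $z\in S$, $y\notin S$ and $m(B^S(y))>0$. It is determined
by the weights of the edges with no endpoint in $S$.

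Suppose that all edges of $U(S)$ have weight greater than $t$. Any $v\in
B(S)\setminus S$ satisfies
\[
t\ge T(v,S)=\min_{zy}\big[w(zy)+T_{\Z^d\setminus S}(y,v)\big],
\]
the minimum being over the finitely many edges leaving $S$. A minimizing
edge has weight at most $t$, so it is not in $U(S)$. Hence $B(S)$ is
covered by $S$ and finitely many sets $B^S(y)$ with $m(B^S(y))=0$. Thus
$m(B(S))=0$ and $S\cap H=\emptyset$. By independence,
\begin{equation}\label{4.2}
\E\big[(1-F(t))^{|U(S)|}\big]\le\P\{S\cap H=\emptyset\}.
\end{equation}
By mixing, the covariance of the events $\{0\in H\}$ and $\{v\in H\}$
tends to zero as $|v|\to\infty$. The variance of $|S\cap H|$ is therefore
$o(|S|^2)$ as $|S|\to\infty$, uniformly in the shape of $S$. Since
$\P\{0\in H\}>0$, Chebyshev's inequality shows that the right hand side of
(\ref{4.2}) tends to zero uniformly. As $F(t)<1$, we conclude that
$|U(S)|\to\infty$ in probability, again uniformly. Consequently,
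\begin{equation}\label{4.3}
\kappa_n:=\sup_{n<|S|<\infty}\E\big[(1-q)^{|U(S)|}\big]\longrightarrow0
\qquad(n\to\infty).
\end{equation}

Let $S_n=\{z\in\La_n:T_{\La_n}(0,z)\le\eps\}$. If $\rho(0)<\eps$, this
connected set meets $\partial\La_n$, so $|S_n|>n$. Fix $S$ with $0\in
S\subset\La_n$. As in (\ref{2.3}), we have $S_n=S$ if and only if
$T_S(0,z)\le\eps$ for all $z\in S$ and $w(zy)>\eps-T_S(0,z)$ for all
neighbours $z\in S$ and $y\in\La_n\setminus S$. Condition on this event
and on the weights inside $S$. The weights of the edges leaving $S$ are
then independent. Each is either unconditioned or conditioned to exceed a
number in $[0,\eps]$, so it is at most $t$ with probability at least $q$.
The set $U(S)$ is independent of these weights and keeps its law.

If an edge $zy\in U(S_n)$ has weight at most $t$, then $y\in H$ and
$T(0,y)\le\eps+t\le2t$. Summing over the values of $S_n$, we get
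\[
\P\{\rho(0)<\eps,\ T(0,H)>2t\}\le\kappa_n .
\]
The lemma follows from (\ref{4.3}). \qed

\begin{theorem}\label{t4.1} Let $d\ge2$ and let $F$ satisfy (\ref{1.2}).
Then a.s.\ $T(x,y)\le\rho(x)+\rho(y)<\infty$ for all $x,y\in\Z^d$.
\end{theorem}

\pf Finiteness was proved in Lemma~\ref{l4.1}. For each $n$ take a
self-avoiding path of time $\rho_n(x)$ from $x$ to $x+\partial\La_n$. A
subsequence of these paths converges to an infinite self-avoiding path
from $x$ whose total time is at most $\rho(x)$. If $x'$ lies far enough
along it, the remaining time is less than $\eps$. Then $\rho(x')<\eps$ and
$T(x,x')\le\rho(x)$. Lemma~\ref{l4.3} gives $T(x,H)\le\rho(x)+2t$, and the
same holds for $y$. By Lemma~\ref{l4.2},
\[
T(x,y)\le\rho(x)+\rho(y)+8t .
\]
This holds a.s.\ for each small $t>0$. Let $t\to0$ along a sequence. \qed

\begin{theorem}\label{t4.2} Under the same assumptions, $T(0,x)$ converges
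in law as $|x|\to\infty$ to the sum of two independent copies of
$\rho(0)$. Let $G(s)=\P\{\rho(0)\le s\}$. Then a.s.\ the ball
$\{x:T(0,x)\le t\}$ is finite for all $t<\rho(0)$, and
\begin{equation}\label{4.4}
\lim_{n\to\infty}\frac{|\{x\in\La_n:T(0,x)\le t\}|}{|\La_n|}
=G(t-\rho(0))>0\qquad\mbox{for all }t>\rho(0).
\end{equation}
\end{theorem}

\pf If $|x|>2r$, the boxes $\La_r$ and $x+\La_r$ are disjoint. A path from
$0$ to $x$ must leave the first and cross into the second, so
Theorem~\ref{t4.1} gives
\begin{equation}\label{4.5}
\rho_r(0)+\rho_r(x)\le T(0,x)\le\rho(0)+\rho(x).
\end{equation}
The two terms on the left are independent. The difference
$\rho(x)-\rho_r(x)$ has a law that does not depend on $x$, and it tends to
zero a.s.\ as $r\to\infty$. This proves the convergence in law.

If $t<\rho(0)$, then $\rho_r(0)>t$ for some $r$, and the ball lies in
$\La_r$. Now let $G_r$ be the distribution function of $\rho_r(0)$. By the
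ergodic theorem, the sets $\{x:\rho(x)\le s\}$ and $\{x:\rho_r(x)\le s\}$
have densities $G(s)$ and $G_r(s)$. This holds a.s.\ for all $r$ and all
real $s$ at once: take first the rational $s$ and the atoms of these laws,
and then use monotonicity. By (\ref{4.5}), the lower density of the ball
is at least $G(t-\rho(0))$. Its upper density is at most
$G_r(t-\rho_r(0))$, which decreases to $G(t-\rho(0))$ as $r\to\infty$.
The positivity in (\ref{4.4}) comes from Lemma~\ref{l4.1}. \qed

For exponential weights, Theorems~\ref{t2.1} and \ref{t4.1} give
$\E\,T(x,y)\le2p_c$, which is statement (iv) of the introduction.
Condition (\ref{1.2}) is not necessary for boundedness, since for $d=2$
the weaker condition (\ref{1.5}) suffices. Our use of linear growth lies
in Lemma~\ref{l2.2}, where an edge that has just been reached must ring at
a rate bounded below. The present argument does not decide whether
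(\ref{1.5}) is sufficient in every dimension.

\end{document}
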